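# Exact Sampling of Markov Chains in Constant Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare two weak models for generating a distribution from random bits: algorithms with logarithmic memory, and circuits of constant depth and polynomial size ($\mathsf{AC}^0$). We prove that the second model samples everything the first one does, with no error at all. More precisely, the whole trajectory of an $n$-step Markov chain with polynomially many states and dyadic transition probabilities of polynomial length is the exact output distribution of an $\mathsf{AC}^0$ circuit. The chain may depend on time, and no mixing is assumed. In particular, $\mathsf{AC}^0$ samples the pair $(y,f(y))$ exactly whenever $f$ has a read-once branching program of polynomial size.

## 1 Introduction

The complexity of sampling asks which resources are needed to turn uniform random bits into a prescribed distribution. Two restricted models have received particular attention. One is $\mathsf{AC}^0$ [15, 16]. The other consists of the *small-space sources*, which emit their output from left to right while remembering $O(\log n)$ bits [7, 11]. Such a source is a function of a Markov chain with polynomially many states.

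**Motivation.** Sampling can be much easier than computing. Parity is not in $\mathsf{AC}^0$, yet $\mathsf{AC}^0$ samples the pair $(y,\mathrm{parity}(y))$ for uniform $y$ [4]. The same holds for inner product [10]. Both functions are computed in one pass with little memory. This raises a general question: can $\mathsf{AC}^0$ sample every small-space source?

**State of the Art.** Two families of sources are well understood.

- Viola [16] samples $(y,\sum_i y_i)$, and hence $(y,\mathrm{majority}(y))$, within statistical distance $2^{-n}$. Lovett and Viola asked for an $\mathsf{AC}^0$ bijection onto the latter pairs, which would in particular be an exact sampler [5, 15].
- The recent paper [18, Appendix E] records the question of sampling random walks and treats a *fixed* finite chain. Its trajectories can be sampled exactly if and only if their probabilities are dyadic. The same paper handles input-output pairs of regular languages.

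For a general chain, one can sample the middle state and recurse on both halves. This takes $\log n$ dependent rounds. Guessing all the states on a branch of the recursion removes the dependence, but with $w$ states it requires $w^{\log n}$ guesses.

**Contributions.** We answer the question positively and with zero error, for all chains with polynomially many states. The proof has three ingredients.

1. We cut a trajectory at times that depend on the trajectory itself, so that the states on each branch of the recursion can be predicted from $O(\log n)$ bits.
2. We evaluate any such predictable recursion in constant depth, keeping an exact formula for the output law.
3. We recover the trajectories that this procedure misses. They factor into rare pieces, and the rarity of a piece pays for guessing its endpoint.

We borrow several ideas. The second step uses correlated sampling [9, 12], identifies a sample by a short hash as in [6], and verifies guesses in parallel as in [3, 14]. We also use random shifts [13], consistent approximate prefix sums [8], and a covering argument in the spirit of [17].

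**Organization of the Paper.** Section 2 fixes the model. Section 3 states the theorem and reduces it to three propositions. Section 4 develops the circuit tools, and Section 5 the cutting procedure. The three propositions are proved in Sections 6 and 7.

## 2 Preliminaries

Throughout, $N\ge4$ is a size parameter, *polynomial* means at most $N^{O(1)}$, and all implied constants are absolute. A rational is *short* if it has polynomially many bits. Logarithms are binary, $\log^+=\max(\log,0)$, and $[w]=\{1,\dots,w\}$.

**Circuits.** Unless stated otherwise, a *circuit* is non-uniform, has unbounded fan-in AND, OR and NOT gates, and has constant depth and polynomial size. It is standard that circuits can:

- look up a table with polynomially many entries;
- add or compare two integers of polynomial length, and add $O(\log N)$ integers of $O(\log N)$ bits;
- select the first of polynomially many items that passes a test.

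We also use approximate counting [1, 2]. For each constant $c$, given a string of polynomial length with $k$ ones, a circuit computes an integer between $k$ and $(1+\frac1{c\log N})k$.

**Randomized Circuits.** A *randomized circuit* has independent extra inputs, each uniform in some $\mathbb Z/b\mathbb Z$ with $b$ of polynomial length. Together they form its *seed*. Seeds form a group in which circuits can add. The circuit is *fair* if its seed consists of uniform bits.

A randomized circuit *generates* a function $\mu$ if it outputs each $x$ with probability exactly $\mu(x)$, and fails with the remaining probability. A function $g$ is a *coin* if some randomized circuit accepts each input $x$ with probability exactly $g(x)$. If $\mu$ is generated and $g$ is a coin, then $\mu g$ is generated. In particular, we may multiply $\mu$ by any short rational in $[0,1]$.

**Chains.** A *chain* is a random sequence $X=(X_0,\dots,X_n)$ in $[w]$, where $X_0$ is fixed and $X_t$ is drawn from row $X_{t-1}$ of a stochastic matrix $K_t$. It has *size at most $N$* if $n,w\le N$ and all entries are rationals of at most $N$ bits.

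We write $P$ for its law, and $P(x_R)$ and $P(x_R\mid x_{R'})$ for marginal and conditional probabilities on sets of times. A *segment* is the chain started in some state at time $s$ and stopped at time $t\ge s$. The *bridge* on $[l,r]$ is the law of the interior states given $x_l$ and $x_r$. Its restriction to any set of times is a chain of polynomial size.

Every chain has a very inefficient exact sampler.

**Fact 1.** *For a chain of size at most $N$, some randomized circuit generates $\gamma P$, where $\gamma=2^{-a}$ and $a$ is a polynomial integer. It can be chosen fair if every $P(x)$ is dyadic.*

*Proof.* Let $D$ be a common denominator of the $P(x)$ of polynomial length, chosen as a power of two in the dyadic case. A polynomial-size circuit of unrestricted depth computes $DP(x)$. Guess $x$ and the values of all its gates using $a$ uniform bits, and check the gates in parallel. Keep $x$ if the checks pass and a uniform element of $[D]$ is at most $DP(x)$. ∎

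## 3 Overview of the Main Result

**Theorem 2.** *For every chain of size at most $N$, a randomized circuit of depth $O(1)$ and size $N^{O(1)}$ generates $P$. In particular, it never fails. If every $P(x)$ is dyadic, the circuit can be chosen fair.*

The last condition is necessary, since a fair circuit produces only dyadic probabilities.

**Corollary 3.** *Fair $\mathsf{AC}^0$ circuits sample the following distributions exactly:*

1. *the output, on a fixed input of length $n$, of a machine with $O(\log n)$ space and polynomial time that tosses fair coins and writes on a one-way output tape;*
2. *the pair $(y,f(y))$ for uniform $y\in\{0,1\}^n$, when $f$ has a read-once branching program of polynomial size.*

*Moreover, a chain with arbitrary real probabilities is sampled within statistical distance $\varepsilon$ by a fair circuit of constant depth and size $\mathrm{poly}(n,w,\log\frac1\varepsilon)$.*

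*Proof.* For item 1, take as states the configurations, extended by the length and last symbol of the output. For item 2, walk through the program with uniform answers, recording the edge used at each step. Read $y_i$ from the step that queries it, or take a fresh bit if there is none. For the last claim, round each row to a distribution with $O(\log(nw/\varepsilon))$ binary digits. ∎

Item 2 covers every symmetric function, majority included.

The proof of Theorem 2 goes through a weaker notion. A *partial sampler with loss $\delta$* for $P$ generates $c\,P\,g$, where $c\ge N^{-O(1)}$ is a short rational and $g$ is a coin with $\mathbb E_P[1-g]\le\delta$. The important requirement is that $g$ is a coin, so the distortion can be reproduced exactly from $x$.

**Proposition 4.** *Every chain of size at most $N$ and length $n\le\log N$ has a partial sampler with loss $3/N$.*

**Proposition 5.** *Assume Theorem 2 for all $N$ and all chains of length at most $\log N$. Then every chain of size at most $N$ has a partial sampler with loss $3/N$.*

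**Proposition 6.** *If all segments of a chain of size at most $N$ have partial samplers with loss $1/(96N^3)$, then the chain satisfies the conclusion of Theorem 2.*

These propositions imply the theorem. Replacing $N$ by $288N^3$ in the first two gives the loss required by the third. Propositions 4 and 6 then settle chains of length at most $\log N$, and Propositions 5 and 6 settle all chains.

## 4 Tools for Exact Sampling: Coins, Tree Processes

### 4.1 Rescaling a Coin

Our first tool multiplies a small unknown probability by a large known factor, exactly.

**Lemma 7.** *Let $p$ be a coin, let $N^{-O(1)}\le\eta\le1$, and put $u(x)=\max(p(x),\eta)$. A deterministic circuit computes an integer power of two $\hat p(x)$ such that $4u\le\hat p\le48u$ and $p/\hat p$ is a coin.*

*Proof.* We first recall, following [8], how to give the $k$ ones of a string of polynomial length $m=2^d$ distinct *slots* in $[2k]$. Let $\epsilon=1/(2d+2)$. For each dyadic block $I$ of length $2^j$ with $k_I$ ones, compute $e_I\in[k_I,(1+\epsilon)k_I]$ and set $c_I=\lfloor(1+\epsilon)^je_I\rfloor$. Then $c_I\ge k_I$, and $c_I$ is at least the sum of the values of the two halves of $I$. The value of the whole string is at most $2k$. The one at position $i$ receives the slot $1+\sum c_I$, summed over the maximal dyadic blocks to the left of $i$.

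Now choose seeds $r_1,\dots,r_m$ for $p$. Let $k(x,r)$ count the indices $i$ such that the seed $r+r_i$ accepts $x$. Take for $m\ge1/\eta$ a large enough polynomial power of two. By Chernoff's bound and a union bound, the $r_i$ can be fixed so that
$$|k(x,r)-mp(x)|\le mu(x)/2\qquad\text{for all }x\text{ and }r.$$
Compute $e\in[k(x,0),2k(x,0)]$, so that $\max(e/m,\eta)\in[u/2,3u]$. Let $\hat p$ be the least power of two that is at least $8\max(e/m,\eta)$.

To toss $p/\hat p$, draw $r$ and give slots to the accepting indices. These slots are at most $3mu\le m\hat p$. Accept if a uniform element of $[m\hat p]$ is an occupied slot. This has probability $\mathbb E_r[k(x,r)]/(m\hat p)=p/\hat p$. ∎

### 4.2 Evaluating a Tree Process

A *tree process* labels the nodes of a rooted tree from the top down, with labels in a set $\Omega$. Its law is
$$\Pi(\omega)=\prod_\nu q_\nu(\omega_\nu\mid\omega_{<\nu}),$$
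where the *history* $\omega_{<\nu}$ lists the labels of the proper ancestors of $\nu$. The list $\omega_{\le\nu}$ includes the label of $\nu$ as well.

A *trial* for $\nu$ is a randomized circuit that, on input $h$, generates $\rho_\nu(h)\,q_\nu(\cdot\mid h)$ for some number $\rho_\nu(h)$. Its behavior on histories of probability zero is irrelevant. A *predictor* for $\nu$ is a product distribution on the lists $\omega_{\le\nu}$.

**Proposition 8.** *Suppose that the tree has at most $N$ nodes, that each branch has at most $\log N$ nodes, and that $|\Omega|\le N$. Give each node $\nu$ a trial and a set $\mathcal Q_\nu$ of at most $N$ predictors. Call $\omega$ predictable if, for every $\nu$,*
$$\rho_\nu(\omega_{<\nu})\ge1/N\qquad\text{and}\qquad\Pi(\omega_{\le\nu})\le N\,Q(\omega_{\le\nu})\ \text{ for some }Q\in\mathcal Q_\nu.$$
*Then some randomized circuit generates $\Pi g$, where $g$ is a coin and*
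$$\sum_{\omega\text{ predictable}}\Pi(\omega)(1-g(\omega))\le1/N.$$

*Proof.* We describe a sequential sampler and then evaluate it in parallel.

**Tickets.** Fix a node and a history, and omit them from the notation. Both $\rho$ and $W(z)=\rho q(z)$ are coins. Apply Lemma 7 to them with $\eta=N^{-5}$. Let $H$ be the least power of two that is at least $12/\eta$. Then $H\hat W(z)/\hat\rho$ is an integer in $[H^2]$.

Each node has a polynomially long list of independent *tickets*. A ticket is a uniform triple $(z,y,s)\in\Omega\times[H^2]\times\{0,1\}^L$, where $L=O(\log N)$ is chosen below. It is *eligible* if $y\le H\hat W(z)/\hat\rho$. It *wins* if it is eligible and a toss of $W(z)/\hat W(z)$ accepts. Each ticket has its own seed for this toss, which is reused for all histories.

A ticket wins with label $z$ with probability exactly
$$\kappa\,q(z),\qquad\text{where }\kappa=\frac{\rho}{|\Omega|H\hat\rho}.\tag{1}$$
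If $\rho\ge1/N$, then $\kappa\ge1/(48|\Omega|H)$. The *sequential labeling* gives each node the label of its first winner, from the top down.

**The Circuit.** For a distribution $Q$ on $\Omega$, call a ticket *$\lambda$-plausible* if $y\le H2^{\lambda/2}Q(z)$. A binary string of length $\lambda$ *selects* the first $\lambda$-plausible ticket whose component $s$ begins with that string. Selection does not involve the history.

A *guess* for $\nu$ consists of a predictor in $\mathcal Q_\nu$ and one string for each node on the path to $\nu$, of total length at most $L$. There are polynomially many guesses. Using the factors of its predictor, a guess selects tickets along the path and so proposes a list of labels. It is discarded if some string selects nothing.

For every guess, the circuit checks at all nodes of the path simultaneously that the proposed label is that of the first winner for the proposed history. By induction along the path, a proposal passes exactly when it agrees with the sequential labeling. The circuit outputs that labeling if every node has a passing proposal, and fails otherwise.

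**The Output Law.** Say that the tickets *describe* $\omega$ if, for every $\nu$, some guess proposes $\omega_{\le\nu}$. The circuit outputs $\omega$ exactly when $\omega$ is the sequential labeling and the tickets describe it.

Define the coin $g(\omega)$ as follows. At each node $\nu$, draw tickets and find the first winner for the history $\omega_{<\nu}$, rejecting if there is none. Replace this winner by a uniform eligible ticket with label $\omega_\nu$. Accept if the resulting lists describe $\omega$.

By (1), the probability that $\nu$ draws a given list and its first winner has label $\omega_\nu$ equals $q_\nu(\omega_\nu\mid\omega_{<\nu})$ times the probability that this replacement produces the list. Multiplying over the nodes, we see that the circuit generates $\Pi g$.

**The Loss.** For the analysis, extend each $s$ to an infinite random string, and draw a label directly from $q$ when there is no winner. The labeling then has law $\Pi$. We bound the probability that it is predictable while the circuit fails.

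With long enough lists, every node with $\rho\ge1/N$ has a winner, except with probability $N^{-2}$. Except with a further probability $N^{-2}$, every chosen label $z$ has $q(z)\ge N^{-4}$. For a predictable labeling this gives $W(z)\ge\eta$, and therefore
$$\hat W(z)/\hat\rho\le12\,q(z).\tag{2}$$

Fix $\nu$ and $Q=Q_1\otimes\dots\otimes Q_k\in\mathcal Q_\nu$. Consider the $j$th node on the path, conditioned on everything drawn above it, and suppose $\rho\ge1/N$. A ticket is $\lambda$-plausible for $Q_j$ with probability at most $48\kappa2^{\lambda/2}$. So the expected number of such tickets before the first winner is at most $48\cdot2^{\lambda/2}$. One of them shares the winner's first $\lambda$ bits with probability at most $48\cdot2^{-\lambda/2}$.

Let $\xi_j\ge0$ be least such that this collision occurs for no $\lambda\ge\xi_j$. Put $\xi_j=0$ if $\rho<1/N$ or there is no winner. The conditional expectation of $2^{\xi_j/4}$ is $O(1)$.

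Write $q_j$ and $Q_j$ also for the probabilities of the chosen label. The conditional expectation of $\max(1,Q_j/q_j)$ is at most $2$. Multiply these expectations along the path and use $k\le\log N$. Markov's inequality gives
$$\sum_j\xi_j=O(\log N)\qquad\text{and}\qquad\sum_j\log^+(Q_j/q_j)=O(\log N)$$
for all $\nu$ and $Q$ at once, except with probability $2N^{-2}$.

Now let $Q$ witness predictability at $\nu$. Then
$$\sum_j\log^+\frac{q_j}{Q_j}=\log\frac{\Pi(\omega_{\le\nu})}{Q(\omega_{\le\nu})}+\sum_j\log^+\frac{Q_j}{q_j}=O(\log N).$$
Put $\lambda_j=\max(\xi_j,\lceil2\log^+(12q_j/Q_j)\rceil)$. By (2), the winner is $\lambda_j$-plausible, so its first $\lambda_j$ bits select it. We have $\sum_j\lambda_j=O(\log N)$, and we take this bound as $L$. The circuit then succeeds. The exceptional probabilities sum to at most $4N^{-2}\le1/N$. ∎

## 5 Cutting a Trajectory

In this section and the next, we assume that $n\ge2$ and that $X_n$ is fixed. This is harmless: append a step into a fixed state and double $N$.

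For a trajectory $x$ of positive probability and an interval $I=[l,r]$ of length $|I|=r-l$, let
$$\iota(I)=\log\frac{P(x_l,x_r)}{P(x_l)P(x_r)}.$$
We cut $I$ only where the new states reveal little more about either endpoint than the other endpoint already does. When we find no such place, we double the tolerance.

### 5.1 Tasks and Routes

A *task* $(I,B,M)$ consists of an interval $I=[l,r]$ with $|I|\ge2$, a *budget* $B$ that is a power of two, and a set $M\subseteq I$ of at most two *marks*. The initial task is $([0,n],1,\emptyset)$.

An interior time $t$ is *left-heavy* if $\iota([l,t])>\iota(I)+16B$. It is *right-heavy* if $\iota([t,r])>\iota(I)+16B$.

Bisect $I$ to depth $B$, splitting $[a,b]$ at $\lfloor(a+b)/2\rfloor$ and leaving unit intervals intact. This gives *cells* of length at most $\lceil|I|/2^B\rceil$. We descend this bisection twice.

- The first descent goes right if the split point is left-heavy, and left otherwise. It ends in a cell $[u,u']$.
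- The second goes left if the split point is right-heavy, and right otherwise. It ends in a cell $[v',v]$.

The *answer* $\tau\in\{0,1\}^{2B}$ lists the results of these tests, padded with zeros. It determines a set $R$ of *revealed* times and the *children* of the task.

- If $u'\le v'$, then $R=\{u',v'\}\cup(M\cap[u',v'])$. The children are $([l,u'],2B,\{u\})$, $([v',r],2B,\{v\})$, and $(J,1,\emptyset)$ for each interval $J$ between consecutive elements of $R$.
- If $u'>v'$, then $R=\emptyset$ and the only child is $(I,2B,\{u,u'\})$.

Children whose interval has length one are discarded.

**Fact 9.**

*(a) If $R\ne\emptyset$, then $P(x_l\mid x_{\min R})\le2^{16B}P(x_l\mid x_r)$ and $P(x_r\mid x_{\max R})\le2^{16B}P(x_r\mid x_l)$.*

*(b) The marks of a child of budget $2B$ cut its interval into parts, each contained in a cell, in $[l,u]$, or in $[v,r]$. Moreover, $u$ is left-heavy unless $u=l$, and $v$ is right-heavy unless $v=r$.*

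*Proof.* In (a), both $u'$ and $v'$ are interior. So $u'$ was found not left-heavy and $v'$ not right-heavy, which gives the two inequalities. Item (b) follows from the definitions, once we note that $u'>v'$ forces $v\le u'$, because both descents end in cells of the same partition. ∎

A *route* is a sequence of tasks that starts with the initial task, together with an answer for each task but the last, such that each task is a child of the previous one under that answer. A trajectory *follows* the route if it gives these answers. The *cost* of the route is the sum of its budgets. The route is *short* if its cost is at most $60\log N$.

A route of cost $S$ is determined by its concatenated answers and one time interior to its last interval. Hence there are at most $N4^S$ routes of cost $S$, and at most $N^{122}$ short routes.

We need two properties of routes.

**Lemma 10.** *With probability at least $1-3/N^2$, the trajectory $X$ follows only short routes.*

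**Lemma 11.** *Fix a short route. Let $R_1,\dots,R_k$ be the sets revealed before its last task, and let $R$ be their union. There is a polynomial set of distributions $Q$ on $x_R$, each making $x_{R_1},\dots,x_{R_k}$ independent, with the following property. Except with probability $4N^{-125}$, if $X$ follows the route, then $P(X_R)\le N^{O(1)}Q(X_R)$ for some $Q$ in the set.*

Call $x$ *typical* if it follows only short routes and satisfies the inequality of Lemma 11 for each of them. Together, the lemmas give
$$\Pr[X\text{ is not typical}]\le3/N^2+4/N^3\le1/N.\tag{3}$$

### 5.2 Proof of Lemma 10

Let $E$ be the event that $|\iota(I)|\le5\log N$ for every interval $I$. We have $\mathbb E[2^{-\iota(I)}]\le1$ and $\iota([l,r])\le-\log P(x_l)$. A union bound therefore gives $\Pr[E]\ge1-2/N^2$.

On $E$, a task with $B\ge\log N$ has unit cells and no heavy time. Then $u'=l+1$ and $v'=r-1$, so it has no child of budget $2B$. Thus all budgets are below $2\log N$.

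Fix a route of cost $S>60\log N$, and suppose that $x\in E$ follows it. Divide the route into *epochs*, starting a new one at each task of budget $1$. An epoch whose last budget is $B$ costs less than $2B$. In particular, the final epoch costs less than $4\log N$.

Consider any other epoch. Let $B$ be its last budget, and let $I'$ be the first interval of the next epoch. A task of budget $1$ reveals at most one time, so $B\ge2$. Let $A$ be the interval of the epoch's task of budget $B/2$. No mark of the epoch's last task is interior to $I'$. Applied to the task on $A$, Fact 9(b) leaves two cases.

1. The interval $I'$ lies in a cell of $A$. As $|I'|\ge2$, we get $\lceil\log|I'|\rceil\le\lceil\log|A|\rceil-B/2$. The intervals of a route are nested, so these epochs cost at most $4\lceil\log n\rceil\le8\log N$ in total.
2. Otherwise $I'\subseteq J$, where $J$ is $[l,u]$ or $[v,r]$, and $\iota(J)-\iota(A)>8B$. This exceeds four times the cost of the epoch.

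Let $A_1\supseteq J_1\supseteq A_2\supseteq\dots\supseteq J_p$ be the intervals arising in the second case. They depend only on the route, and
$$\sum_{h<p}\big(\iota(J_h)-\iota(A_{h+1})\big)=\sum_{h\le p}\big(\iota(J_h)-\iota(A_h)\big)+\iota(A_1)-\iota(J_p)\ge4(S-12\log N)-10\log N\ge3S.\tag{4}$$

We show that (4) is unlikely. For fixed intervals $J=[l,r]\supseteq A=[l',r']$, the Markov property gives
$$P(x_{l'},x_{r'}\mid x_l,x_r)\,2^{\iota(J)-\iota(A)}=P(x_{l'}\mid x_l)\,P(x_{r'}\mid x_r).$$
Summing over $x_{l'}$ and $x_{r'}$, we see that $2^{\iota(J)-\iota(A)}$ has expectation at most $1$ given all states outside the interior of $J$.

In (4), the terms before the $h$th depend only on states outside the interior of $J_h$. Successive conditioning and Markov's inequality thus bound the probability of (4) by $2^{-3S}$. Summing over routes adds at most $\sum_{S>60\log N}N4^S2^{-3S}\le1/N^2$ to the probability that $E$ fails. ∎

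### 5.3 Proof of Lemma 11

Let $S$ be the cost of the route, and fix a time $t$ interior to its last interval. Write $y$ and $y'$ for the parts of $x_R$ before and after $t$, and $Y,Y'$ for the corresponding random variables.

Let $L_1,\dots,L_p$ be the nonempty sets among the $R_j\cap[0,t)$. They occur from left to right. For $h<p$, let $[l,r]$ and $B$ be the interval and budget of the task that revealed $L_{h+1}$. Then $l=\max L_h$, and either $r=n$ or $x_r$ is part of $y'$. If $x$ follows the route, Fact 9(a) gives
$$P(x_{L_h}\mid x_{\min L_{h+1}})=P(x_{L_h}\mid x_l)\,P(x_l\mid x_{\min L_{h+1}})\le2^{16B}P(x_{L_h}\mid x_r).$$
Factoring $P(y)$ from right to left, we obtain
$$P(y)\le2^{16S}Q_{y'}(y).\tag{5}$$
Here $Q_{y'}$ draws $x_{L_p}$ from its marginal and each other $x_{L_h}$ from the corresponding $P(\cdot\mid x_r)$, all independently.

There are too many values of $y'$, so we keep only a sample of them. Let $D=N^{125}$. For each possible state $a$ at time $t$, draw $D$ independent copies of $Y'$ given $X_t=a$. Given $Y=y$ and $X_t=a$, the true $Y'$ is one more such copy. Let $\varphi$ be the probability that a copy satisfies (5) with $y$. The probability that $Y'$ does so while none of the $D$ copies does is $\varphi(1-\varphi)^D\le1/D$.

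By averaging, we can fix at most $wD$ values of $y'$ such that, except with probability $1/D$, one of them satisfies (5) whenever $X$ follows the route. The mirror argument gives at most $wD$ distributions that dominate $P(y')$ in the same way.

It remains to join the two sides. With $a=x_t$, we have
$$P(y,y')=\frac{P(a)P(y\mid a)P(y'\mid a)}{P(a\mid y,y')}\le\frac{P(y)P(y')}{P(a)\,P(a\mid y,y')}.$$
Each factor of the last denominator is at least $1/(wD)$, except with probability $1/D$. So the products of one left and one right distribution satisfy the lemma, with the polynomial factor $(wD)^22^{32S}$. ∎

## 6 Building Partial Samplers

Each heaviness test is a table lookup on three states, defined arbitrarily when a probability vanishes. Given $x$, a circuit can therefore find all the short routes that $x$ follows, together with the answers to their last tasks. Call $x$ *finished* if these tasks reveal every time strictly between $0$ and $n$. Typical trajectories are finished.

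### 6.1 Short Chains: Proof of Proposition 4

The *shape* of a finished trajectory is the set of pairs $(I,R)$, with $R\ne\emptyset$, arising from its tasks. Inclusion of intervals makes it a tree. A shape is encoded by a word with one dot per interior time and one pair of brackets per node. Since this word has length at most $3n$, there are at most $2^{6n}\le N^6$ shapes.

Fix a shape $\sigma$ and label each node $(I,R)$ by $X_R$. We do not condition $X$ on having shape $\sigma$. This is a tree process whose labelings correspond to trajectories. The law of a label depends only on the states at the ends of $I$, so a table provides trials with $\rho=1$.

We obtain predictors for a node from the short routes whose nonempty revealed sets are those of its proper ancestors. For each such route, take the distributions of Lemma 11, with a uniform factor for the node itself. Every typical trajectory of shape $\sigma$ is then predictable, provided we apply Proposition 8 with a large enough polynomial $N'\ge N^7$ in place of $N$. We obtain a circuit generating $Pg_\sigma$.

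Choose $\sigma$ uniformly, run its circuit, and keep the output if it is finished and has shape $\sigma$. This generates $cPg$ with $c\ge N^{-6}$. Here $g$ equals $g_\sigma$ on finished trajectories of shape $\sigma$ and vanishes elsewhere, so it is a coin. By (3), the loss is at most $1/N+N^6/N'\le2/N$. ∎

### 6.2 Arbitrary Chains: Proof of Proposition 5

A long chain has too many shapes to guess, so we sample the answers as well.

**The Process.** Take the tree of all short routes. A node is *active* if $X$ follows its route. An active node is labeled by $(\tau,X_R)$, where $\tau$ is the answer to its last task and $R$ is the set that this task reveals. The other nodes are labeled *idle*. The label set is polynomial.

We check that this is a tree process. Order the nodes so that ancestors come first, and condition on the labels of all nodes before $\nu$. The history of $\nu$ determines whether it is active. Suppose that it is, with interval $[l,r]$.

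The conditioning fixes $X_l$ and $X_r$. It is also a conjunction of constraints on single states, since each test compares one state with two states that are already fixed. Active nodes that are incomparable in the tree have intervals with disjoint interiors. So the only constraints inside $[l,r]$ are tests made by ancestors of $\nu$. The interior thus follows the bridge conditioned on those tests, a law that depends only on the history $h$.

Let $\theta(h)$ be the probability, under the bridge, that those tests give their recorded results.

**Trials.** An idle node outputs its label. An active node of budget $B$ chooses $\tau\in\{0,1\}^{2B}$ uniformly. Consider the interior times that are tested by its ancestors, or tested or revealed under the answer $\tau$. There are $O(\log N)$ of them. By hypothesis, we can sample the bridge at these times exactly, using one circuit for each of the polynomially many tuples $(\nu,\tau,x_l,x_r)$.

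Output $(\tau,x_R)$ if the ancestors' tests give their recorded results and the new answer is $\tau$. This is a trial with $\rho_\nu(h)=4^{-B}\theta(h)$.

For a fixed active node, the history is determined by the states $z$ revealed above it, and it has probability at most $P(z)\theta(h)$. So the node is active with $\theta<N^{-123}$ with probability at most $N^{-123}$. Except with probability $1/N$, all nodes therefore have $\rho_\nu\ge N^{-O(1)}$.

**Predictors.** For each node, use the distributions of Lemma 11 on the states, point masses on the answers prescribed by its route, and a uniform factor for its own label. When the node is active, $\Pi(\omega_{\le\nu})\le P(z)$, so these predictors suffice for typical trajectories.

Also give each node the predictors of its ancestors, extended by point masses on *idle*. These suffice when the node is idle, because $\omega_{\le\nu}$ is then determined by the labels down to its last active ancestor.

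**The Sampler.** Apply Proposition 8 with a large enough polynomial in place of $N$. Keep its output if the labels reveal all interior times. Such a labeling determines a finished trajectory $x$, has probability $P(x)$, and is computable from $x$ by a circuit. Hence we generate $Pg$ for a coin $g$. Atypical trajectories, small values of $\theta$, and Proposition 8 each contribute at most $1/N$ to the loss. ∎

## 7 From Partial Samplers to Exact Samplers

We now prove Proposition 6, in three steps. Put $\delta=1/(96N^3)$.

### 7.1 Removing the Coin

Let $P'$ be a segment whose partial sampler generates $cP'g$. Apply Lemma 7 to $p=1-g$ with $\eta=1/96$, and let
$$G=\{x:\hat p(x)\le1/2\}.$$
A circuit decides membership in $G$. Outside $G$ we have $\hat p\ge1$, and hence $p\ge1/48$. Therefore $P'(G)\ge1-48\delta$. Moreover, $2p\,\mathbf 1_G=(p/\hat p)(2\hat p)\mathbf 1_G$ is a coin.

We combine two circuits, using a polynomial integer $m$.

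- The first runs the partial sampler and chooses $j\in\{0,\dots,m-1\}$ uniformly. It keeps $x$ if $x\in G$ and $j$ tosses of $g(x)$ all reject. It generates $\frac cm(1-p^m)P'\mathbf 1_G$.
- The second generates $\gamma P'$ by Fact 1 and requires $m$ tosses of $2p\,\mathbf 1_G$ to accept. It then keeps $x$ with probability $c2^{-m}/(m\gamma)$, which is at most $1$ for a large enough $m$. It generates $\frac cm p^mP'\mathbf 1_G$.

Their equal mixture generates $\frac c{2m}P'\mathbf 1_G$. After scaling down, we may assume that each segment has a circuit generating $c_1P'\mathbf 1_G$, with a common short rational $c_1\ge N^{-O(1)}$. For segments of length zero, we let $G$ contain the only path.

### 7.2 Recovering All Trajectories

Call a path $x_s,\dots,x_t$ *good* if it lies in the set $G$ of its segment. A *block* is a path that is not good, but whose proper prefixes are all good. A *tail* is a path that ends at time $n$ and whose prefixes, itself included, are all good. Every trajectory factors uniquely into blocks followed by a tail, with consecutive factors sharing an endpoint.

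Fix a starting time $s$ and a state. The blocks starting there have total conditional probability
$$\beta\le48n\delta\le\frac1{2nw}.$$
We claim that a circuit outputs each of them with exactly $nw$ times its conditional probability. This is trivial if $\beta=0$, so assume $\beta>0$.

Choose $t\in[n]$ uniformly, failing if $t\le s$. Generate a good path up to time $t-1$, add one step of the chain, and keep the result if it is a block. Each block appears with $c_1/n$ times its probability. Run $m=\lceil2n^2w/c_1\rceil$ copies and take the first success. The factor becomes
$$\frac{1-(1-c_1\beta/n)^m}{\beta}\ \ge\ \frac12\min\Big(\frac{mc_1}n,\frac1\beta\Big)\ \ge\ nw.$$
This factor is a short rational, so we can scale it down to $nw$, which proves the claim. By checking prefixes, we can also output each tail with $c_1$ times its conditional probability.

Now flag each time in $[n]$ independently with probability $1/(n+1)$, and give each flagged time a uniform state. Flag time $0$ with the initial state. From the last flag, run the tail circuit. From every other flag, run the block circuit. If all succeed and each block ends at the next flag in its assigned state, output the concatenation.

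Let $x$ have $k$ blocks. By uniqueness of the factorization, exactly one choice of flags and states can produce $x$. This choice has probability $(\frac n{n+1})^n(nw)^{-k}$. Given it, the factors of $x$ appear with probability $(nw)^kc_1P(x)$. The powers of $nw$ cancel, so we generate $c_2P$ with
$$c_2=\Big(\frac n{n+1}\Big)^nc_1\ge c_1/3.$$

### 7.3 Removing Failure

In the dyadic case, we first make this circuit fair. Replace each uniform element of $\mathbb Z/b\mathbb Z$ by the first number below $b$ among polynomially many uniform $\lceil\log b\rceil$-bit numbers, failing if there is none. This multiplies $c_2$ by a constant that is at least $1/2$. The new $c_2$ is dyadic, as it is the success probability of a fair circuit.

In both cases, fix a seed $r^*$ on which the circuit outputs some trajectory $x^*$, and let $\pi$ be the probability of that seed. Take $\gamma$ from Fact 1. Choose a polynomial $m$ such that $\zeta=(1-c_2)^m\le\pi\gamma$.

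Run $m$ copies and output the first success, or $x^*$ if all fail. Each $x\ne x^*$ now has probability $(1-\zeta)P(x)$.

We make one last change, on the event that the first copy has seed $r^*$. The output on this event is $x^*$. With probability $\zeta/(\pi\gamma)$, run the circuit of Fact 1, and if it succeeds, output its result instead. This adds exactly $\zeta P(x)$ to the probability of each $x\ne x^*$.

Every $x\ne x^*$ thus has probability $P(x)$. Since the circuit never fails, the same holds for $x^*$. In the dyadic case, $\pi$ and $\gamma$ are powers of two and $\zeta$ is dyadic, so fair bits suffice. This proves Proposition 6, and with it Theorem 2. ∎

## 8 Conclusion

Polynomial-size circuits of one fixed depth sample every small-space source exactly. A distribution that is hard to sample in $\mathsf{AC}^0$, at any level of error, is therefore also hard to sample with logarithmic memory.

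Our circuits are non-uniform, and we have not optimized their depth or the exponent of their size. They use polynomially many random bits, so they do not provide the bijection asked for in [15]. We also leave open whether decision trees of depth $O(\log n)$ suffice for approximate sampling, and whether Theorem 2 extends to Markov chains indexed by trees.
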